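# The local central limit theorem for two-dimensional Coulomb gases at the optimal scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth bulk linear statistic of a two-dimensional Coulomb gas of $N$ particles, at any inverse temperature, whose test function sees about $n$ particles. Leblé and Zeitouni proved a local central limit theorem for windows of length $\gg n^{-1}\log N$. We prove it for windows of length $e^{-cn^2}$, and show that it can fail for windows of length $e^{-Cn^2}$. After removing mass $e^{-cn^2}$, the law has a density which converges to the Gaussian density uniformly and in $L^1$. Up to logarithms, the rate is $n^{-1/4}$, improving to $n^{-1/2}$ after exact centering and to $n^{-3/4}$ after exact standardization. The main step controls the anisotropy by means of discontinuous measure-preserving maps that slip along a random line.

## 1. Introduction

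### 1.1 Setting

Let $g(x)=-\log|x|$, let $\beta>0$, and let $\mu_0$ be a compactly supported probability density on $\mathbb R^2$. Put
$$M=\sum_{i=1}^N\delta_{x_i}-N\mu_0,\qquad F=\frac12\iint_{x\ne y}g(x-y)\,dM(x)\,dM(y).$$
The Coulomb gas is the probability measure
$$d\mathbb P\propto\exp\Big(-\beta F-\beta\sum_i\zeta(x_i)\Big)\,dx_1\cdots dx_N .$$
Here $\zeta\ge0$ is any measurable function, possibly depending on $N$, for which this measure can be normalized. We study $X=M(\varphi)=\int\varphi\,dM$ under the following hypotheses, with $\Lambda\ge1$ and $\kappa\in(0,\frac12)$ fixed.

* **(H1)** $\mu_0\le\Lambda$ everywhere. On an open set $U$ we have $\zeta=0$ and $\mu_0\ge1/\Lambda$, and $\mu_0$ is $C^2$ with first and second derivatives bounded by $\Lambda$.
* **(H2)** $\varphi\in C^3$ is supported in a disc $B(\bar x,\ell)$ with $\ell\le\Lambda$. Moreover $\|D^j\varphi\|_\infty\le\Lambda\ell^{-j}$ for $j\le3$, and $\int|\nabla\varphi|^2\ge1/\Lambda$.
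* **(H3)** $\operatorname{dist}(\operatorname{supp}\varphi,U^c)\ge\max(\ell/\Lambda,\,N^{\kappa-1/2})$.

These hypotheses cover the macroscopic and mesoscopic cases of [LZ], with $\ell$ a constant multiple of the scale used there. Set
$$n=N\ell^2,\qquad \sigma^2=\frac1{2\pi\beta}\int|\nabla\varphi|^2,\qquad b=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int\Delta\varphi\,\log\mu_0 .$$
Integration by parts gives $b=O(\ell^2)$, so $b\to0$ in the mesoscopic case. Let $\gamma_{m,v}$ be the Gaussian density with mean $m$ and variance $v$, and let $Z$ have density $\gamma_{b,\sigma^2}$.

### 1.2 Previous results

The central limit theorem for $X$ is due to Rider–Virág [RV] and Ameur–Hedenmalm–Makarov [AHM] for $\beta=2$. For all $\beta$ it is due to Leblé–Serfaty [LS] and Bauerschmidt–Bourgade–Nikula–Yau [BBNY]. For general $\beta$, the best refinements I know of are the following.

* **Local CLT.** Leblé and Zeitouni [LZ] prove $\mathbb P(|X-y|<\epsilon)\sim\mathbb P(|Z-y|<\epsilon)$ for $n^{-1}\log N\ll\epsilon\ll1$. They assume $\varphi\in C^5$, $\mu_0\in C^3$, and a fixed distance to the boundary.
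* **Rate.** Serfaty [S1], [S2, Ch. 10] proves convergence of Laplace transforms as soon as $n\to\infty$. Her free energy expansion gives an error of order $n^{-1/8}$, up to logarithms.

For the one-dimensional log-gas, total variation rates and convergence of densities are proved in [AHMP]. Recent two-dimensional work treats Gaussian fluctuations as $\beta\downarrow0$ [BL], and higher cumulants, rigorously for $\beta=2$ [BLS].

### 1.3 New results

Constants $c,C,n_0>0$ depend only on $\beta,\Lambda,\kappa$. Write
$$\|f\|_*=\|f\|_{L^1(\mathbb R)}+\|f\|_{L^\infty(\mathbb R)},\qquad \delta_n=n^{-1/4}(\log n)^{1/2}.$$

**Theorem 1.** *Assume (H1)–(H3) and $n\ge n_0$. The law of $X$ is the sum of a nonnegative density $p$ and a nonnegative measure of mass at most $e^{-cn^2}$, and*
$$\|p-\gamma_{b,\sigma^2}\|_*\le C\delta_n,\qquad \|p-\gamma_{\mathbb EX,\sigma^2}\|_*\le C\delta_n^2,\qquad \|p-\gamma_{\mathbb EX,\operatorname{Var}X}\|_*\le C\delta_n^3 .$$
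*Moreover $|\mathbb EX-b|\le C\delta_n$ and $|\operatorname{Var}X-\sigma^2|\le C\delta_n^2$.*

In particular, for every Borel set $E\subset\mathbb R$,
$$|\mathbb P(X\in E)-\mathbb P(Z\in E)|\le C\delta_n\min(1,|E|)+e^{-cn^2}.$$
Hence, uniformly for $y$ in compact sets,
$$\mathbb P(|X-y|<\epsilon)=\mathbb P(|Z-y|<\epsilon)\,(1+O(\delta_n))\qquad\text{for all }\epsilon\ge e^{-cn^2/2}.\tag{1.1}$$

**Theorem 2.** *If in addition $\operatorname{dist}(\bar x,U^c)\ge10\ell+N^{\kappa-1/2}$, then*
$$\mathbb P\Big(X=-N\int\varphi\,d\mu_0\Big)\ge e^{-Cn^2}.$$
*So if $\int\varphi\,d\mu_0=0$, the local CLT at $y=0$ fails for $\epsilon\le e^{-2Cn^2}$.*

Thus the range in (1.1) is optimal up to the constant in the exponent. Theorem 1 also gives convergence in total variation, at rates better than $n^{-1/8}$. Compared with [LZ], it needs less regularity, lets the support approach the boundary, and lets $n\to\infty$ arbitrarily slowly. I do not claim that the polynomial rates are optimal.

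### 1.4 Method and credits

Sections 3 and 4 obtain the a priori estimates from Lagrange interpolation and the displacement of one particle. The identity for displacing one particle appears in [A, AR], and related arguments appear in [T, CH]. Other estimates on the potential are in [LLZ, P]. The order $e^{-\Theta(n^2)}$ for holes is the classical prediction of [JLM], and upper bounds of this order also follow from [S1] under the hypotheses made there.

Section 5 is the main new step. It shows that a stress tensor of Irving–Kirkwood type [IK] is nearly isotropic. This replaces the free energy expansions used in [LS, BBNY, S1]. The average over half-planes is a device from discrepancy theory [Al].

Sections 6 and 7 combine the transport field of [LS, LZ] with Stein's method, in the spirit of [LLW, AHMP, HLN].

The only substantial result we quote is the following.

**Hörmander's theorem** [H, Theorem 4.4.2]. *If $\phi$ is subharmonic on $\mathbb C$ and $\int|f|^2e^{-\phi}<\infty$, there is $u$ with $\bar\partial u=f$ and $\int|u|^2e^{-\phi}(1+|z|^2)^{-2}\le\int|f|^2e^{-\phi}$.*

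## 2. Notation and deterministic bounds

We rescale by $x\mapsto\sqrt N(x-\bar x)$ and keep the names $x_i,M,F,\varphi,\zeta$. This changes $F$ by a constant and leaves $X,b,\sigma$ unchanged. Now $M=\sum\delta_{x_i}-\mu$, where $\mu(x)=\mu_0(\bar x+x/\sqrt N)$ has mass $N$. The function $\varphi$ is supported in $B_R=B(0,R)$, where $R=\sqrt n$. Discs are closed, and $\#B$ is the number of particles in $B$.

Let $\Omega$ be the image of $U$, let $d(x)=\operatorname{dist}(x,\Omega^c)$, and let $\Omega_0=\{d\ge N^\kappa/4\}$. Let $L$ be the largest power of $2$ not exceeding $R/(200\Lambda)$, and put $\mathcal D=\{1,2,4,\dots,L\}$. On $\Omega$ we have $|D^j\mu|\le CL^{-j}$ for $j\le2$.

By (H3), the $100L$-neighbourhood of $\operatorname{supp}\varphi$ lies in $\{d\ge N^\kappa/2\}$. All discs in Sections 5–7 lie in this neighbourhood. Since $n\ge n_0$, both $N$ and $L$ are large.

Fix a smooth radial probability density $\chi$ supported in $B_1$. Put $\chi_r=r^{-2}\chi(\cdot/r)$ and $g_r=g*\chi_r$. Then $g_r\le g$, with equality outside $B_r$. For functions $u(x)$ and kernels $K(x,y)$, define
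$$\|u\|_{k,r}=\max_{j\le k}r^j\|D^ju\|_\infty,\qquad \|K\|_{k,r}=\max_{i,j\le k}r^{i+j}\|D_x^iD_y^jK\|_\infty .$$

The potential $h=g*M$ satisfies $-\Delta h=2\pi M$. For $r\ge1$ let
$$Y(z,r)=1+r^{-2}\int_{B(z,10r)}\big|h-\operatorname{avg}_{B(z,10r)}h\big| .$$
For $k\in\{0,1,2\}$ and $u$ supported in $B(z,8r)$,
$$|M(u)|\le Cr^{2-k}\|u\|_{k,r}\,Y(z,r),\qquad |M|(B(z,9r))\le C\big(r^2+Y(z,r)\big).\tag{2.1}$$
Indeed, $|M(u)|\le r^2\|\Delta u\|_\infty Y(z,r)$ for every $u\in C^2$ supported in $B(z,10r)$. This gives the case $k=2$. Applied to a cutoff function, it gives the mass bound and hence the case $k=0$. For $k=1$, write $u=u*\chi+(u-u*\chi)$.

Let $\mathcal Q[K]=\frac12\iint K\,dM\,dM$. Kernels that are undefined on the diagonal are given the value $0$ there. If $K$ is supported in $B(z,8r)^2$, then applying (2.1) in each variable gives
$$|\mathcal Q[K]|\le Cr^{4-2k}\|K\|_{k,r}\,Y(z,r)^2.\tag{2.2}$$
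For $k=0$ it suffices that $K$ be bounded and measurable.

Finally, $O_3(\epsilon)$ denotes a random variable whose $L^3(\mathbb P)$ norm is at most $C\epsilon$.

## 3. Increments of the potential

We identify $\mathbb R^2$ with $\mathbb C$.

**Lemma 3.1.** *Let $0\le\nu\le\Lambda$ have compact support, and let $v=-g*\nu$. For every $x$ there is a polynomial $Q$ with $|Q(x)|=e^{v(x)}$ and $|Q(z)|\le C(1+|z-x|)^3e^{v(z)}$ for all $z$.*

*Proof.* Take $x=0$. Inside any disc $B(z_0,2)$ we have $v=\operatorname{Re}f_{z_0}+O(1)$ with $f_{z_0}$ holomorphic, because the potential of $\nu1_{B(z_0,2)}$ is bounded there.

Let $\eta$ be a smooth cutoff supported in $B_1$ and equal to $1$ near $0$. Hörmander's theorem with $\phi=2v$ gives $u$ such that
$$\bar\partial u=e^{f_0}\bar\partial\eta/z,\qquad \int|u|^2e^{-2v}(1+|z|^2)^{-2}\le C .$$
Then $Q=\eta e^{f_0}-zu$ is entire. Since $u$ is holomorphic near $0$, we have $|Q(0)|\ge ce^{v(0)}$. Also $\int|Q|^2e^{-2v}(1+|z|)^{-6}\le C$.

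The mean value inequality for $|Qe^{-f_{z_0}}|^2$ on $B(z_0,1)$ now gives the pointwise bound. By Liouville's theorem $Q$ is a polynomial. Multiply it by a constant to normalize $|Q(0)|$. ∎

Put $\alpha=\min(1,\beta)$, $k_0=3+2/\kappa$, $k_1=4+k_0/\alpha$, and
$$\omega(x)=|x|^{-\alpha}(1+|x|)^{-k_0}\in L^1(\mathbb R^2).$$
Fix $r_0$ with $k_1\chi_{r_0}\le1/(2\Lambda)$. Define
$$h_i=h-g(\cdot-x_i),\qquad W_i(y)=e^{\beta(h_i(x_i)-h_i(y))}.$$

**Lemma 3.2.** *Suppose the particles are distinct. Let $J$ be a possibly empty set of indices and $r>0$, with $\sum_{j\in J}\chi_r(\cdot-x_j)\le\mu/2$. Put $h^J=h-\sum_{j\in J}(g-g_r)(\cdot-x_j)$. If $x,y$ are not particles and $d(x)>r_0$, then*
$$e^{\alpha(h^J(x)-h(y))}\le C(1+|x-y|)^\alpha\sum_{i\notin J}\omega(x-x_i)\,\big(1+W_i(y)\big).$$

*Proof.* Apply Lemma 3.1 at the point $x$ to
$$\nu=\mu-k_1\chi_{r_0}(\cdot-x)-\sum_{j\in J}\chi_r(\cdot-x_j)\ge0 .$$
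Let $P(z)=\prod_{i\notin J}(z-x_i)$. Then $\deg Q\le N-|J|-k_1+3<\deg P$, so
$$\frac{Q(x)}{P(x)}=\sum_{i\notin J}\frac{Q(x_i)}{P'(x_i)(x-x_i)} .$$
We have $v-\log|P|=h^J+k_1g_{r_0}(\cdot-x)$ and $h^J\le h$. Therefore
$$e^{h^J(x)}\le C\sum_{i\notin J}e^{h_i(x_i)}\frac{(1+|x-x_i|)^{3-k_1}}{|x-x_i|}.$$
Multiply by $e^{-h(y)}=|y-x_i|e^{-h_i(y)}$, and use $|y-x_i|\le(1+|x-y|)(1+|x-x_i|)$. Then raise to the power $\alpha\le1$, using subadditivity and $e^{\alpha s}\le1+e^{\beta s}$. ∎

Let $\Pi(x_1,x')$ be the density of $\mathbb P$, where $x'=(x_2,\dots,x_N)$. It equals $e^{-\beta h_1(x_1)-\beta\zeta(x_1)}$ times a function of $x'$. Since $\zeta\ge0$,
$$\Pi(x_1,x')\,W_1(y)\le\Pi(y,x')\qquad(y\in\Omega).\tag{3.1}$$

**Proposition 3.3.** *For $x,y\in\Omega_0$ we have $\mathbb Ee^{\alpha|h(x)-h(y)|}\le C(1+|x-y|)^\alpha$.*

*Proof.* Let $\rho(y)=N\int\Pi(y,x')\,dx'$. By Lemma 3.2 with $J=\emptyset$ and by (3.1),
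$$\mathbb Ee^{\alpha(h(x)-h(y))}\le C(1+|x-y|)^\alpha\big(\omega*\rho(x)+\rho(y)\big)\tag{3.2}$$
whenever $d(x)>r_0$ and $y\in\Omega$. It remains to bound $\rho$.

The function $y\mapsto-h_1(y)+\frac{\pi\Lambda}2|y-z|^2$ is subharmonic, and so is the exponential of $\beta$ times it. With (2.1), this gives for $d(z)>1$
$$\rho(z)\le C\,\mathbb E\,\#B(z,1)\le C\min\big(N,\mathbb EY(z,1)\big).\tag{3.3}$$

Let $s=N^{\kappa/2}$, which exceeds $r_0+10$. For $k\ge1$ let $f_k=2+\sup\{\rho(z):d(z)\ge2ks\}$. Then $f_1\le CN$. If $d(x)\ge(2k+1)s$, then
$$\omega*\rho(x)\le Cf_k+Ns^{-k_0}\le Cf_k .$$

Suppose $d(z)\ge2(k+1)s$. For $x,y\in B(z,10)$, (3.2) and Jensen's inequality give $\mathbb E|h(x)-h(y)|\le C\log f_k$. By (3.3),
$$f_{k+1}\le C\log f_k\le C'+f_k/2 .$$
So $f_k\le C$ for $k=\lceil\log_2N\rceil$. For this $k$ we have $(2k+1)s\le N^\kappa/4$. Hence $\rho$ and $\omega*\rho$ are bounded on $\Omega_0$. Apply (3.2) to $(x,y)$ and to $(y,x)$. ∎

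By the inequalities of Minkowski and Jensen, if $B(z,10r)\subset\Omega_0$ then
$$Y(z,r)^2=O_3(\log^2(2r)),\qquad \mathbb Ee^{cY(z,1)}\le C.\tag{3.4}$$
Suppose $K$ is supported in $\{x\in E,\ |x-y|\le r\}$, where $E+B_{11r}\subset\Omega_0$. Inserting $1=\int\chi_r(x-z)\,dz$ and using (2.2), we get
$$\mathcal Q[K]=O_3\big(r^{2-2k}\,|E+B_r|\,\|K\|_{k,r}\log^2(2r)\big).\tag{3.5}$$
Unless stated otherwise, we use (2.2) and (3.5) with $k=2$ when $r\ge2$, and with $k=0$ when $r=1$.

## 4. Undercrowding and holes

**Proposition 4.1.** *If $r\ge C$ and $B(z,2r)\subset\{d\ge N^\kappa/2\}$, then $\mathbb P(\#B(z,r)\le cr^2)\le e^{-cr^4}$.*

*Proof.* Write $B=B(z,r)$, $B'=B(z,r/2)$ and $q_m=\mathbb P(\#B=m)$. Suppose $\#B=m\le c_1r^2$, with $c_1$ small, and let $J$ index the particles in $B$. The hypothesis of Lemma 3.2 then holds.

Inside $B$ we have $\Delta h^J\ge\pi/\Lambda$, so $\operatorname{avg}_Bh^J-\operatorname{avg}_{B'}h^J\ge 3\pi r^2/(32\Lambda)$. Also $\operatorname{avg}_{B'}(h-h^J)\le Cm$. For $c_1$ small enough, it follows that
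$$\operatorname{avg}_Bh^J-\operatorname{avg}_{B'}h\ge cr^2 .$$
Average Lemma 3.2 over $x\in B$ and $y\in B'$, and apply Jensen's inequality. With $\bar\omega=\operatorname{avg}_{x\in B}\omega(x-\cdot)$, we obtain
$$e^{cr^2}\le Cr\,(T+T'),\qquad T=\sum_i\bar\omega(x_i),\quad T'=\sum_{x_i\notin B}\bar\omega(x_i)\operatorname{avg}_{B'}W_i .$$

We first bound $T$. We have $\bar\omega\le C(1+\operatorname{dist}(\cdot,B))^{-k_0}$, so particles farther than $N^\kappa/8$ from $B$ contribute at most $C$ in total. The rest is bounded by a weighted sum of particle counts in unit squares, with total weight at most $Cr^2$. By (2.1), (3.4) and convexity, $\mathbb Ee^{cT/r^2}\le C$. Thus $\mathbb P(T>r^6)\le Ce^{-cr^4}$.

For $T'$, (3.1) and $\int\bar\omega\le C$ give
$$\mathbb E[T';\#B=m]\le CN\,\mathbb P(x_1\in B,\ \#B=m+1)=C(m+1)q_{m+1}.$$
By Markov's inequality, for large $r$ and all $m\le c_1r^2$,
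$$q_m\le Ce^{-cr^4}+e^{-cr^2}q_{m+1}.$$
Iterating gives $q_m\le Ce^{-cr^4}$ for $m\le c_1r^2/2$. Sum over these $m$. ∎

**Proof of Theorem 2.** The extra hypothesis gives $B_{10R}\subset\Omega_0$. Let $\Phi(x)=(R+|x|/2)\,x/|x|$ for $0<|x|\le2R$, and $\Phi(x)=x$ for $|x|>2R$. This is a bijection onto $\{|x|>R\}$ with $2$-Lipschitz inverse. Applying it to every particle and changing variables,
$$\mathbb P(\#B_R=0)=\mathbb E\exp\Big(-\beta(F\circ\Phi-F)+\sum_i\log\det D\Phi(x_i)\Big).$$

Let $m=|M|(B_{4R})\le C(R^2+Y(0,R))$. The Jacobian sum is at least $-Cm$. The change of energy has three parts.

* The interaction of each pair of particles in $B_{4R}$ increases by at most $\log2$.
* The interaction of each moved particle with $\mu1_{B_{4R}}$ changes by at most $CR^2$.
* The potential of $M1_{B_{4R}^c}$ is harmonic inside $B_{4R}$. So on $B_{2R}$ it equals $h*\chi_R-g_R*(M1_{B_{4R}})$, and its oscillation there is at most $C(Y(0,R)+m)$.

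The exponent is therefore at least $-C(R^2+Y(0,R))^2$. Jensen's inequality and (3.4) give $\mathbb P(\#B_R=0)\ge e^{-CR^4}$. On this event $X=-\int\varphi\,d\mu$. The last assertion follows from $\mathbb P(|Z|<\epsilon)\le C\epsilon$. ∎

## 5. The stress is nearly isotropic

### 5.1 The stress tensor

Let $w_1=g-g_1$, and $w_r=g_{r/2}-g_r$ for $2\le r\in\mathcal D$. Sums over scales always run over $\mathcal D$. For $\lambda\in\mathcal D$ we have $g=\sum_{r\le\lambda}w_r+g_\lambda$.

Each $w_r$ is radial and supported in $B_r$. For $r\ge2$ we have $|D^jw_r|\le C_jr^{-j}$. For $r=1$ we have $0\le w_1\le C+\log_+(1/|x|)$, and $|D^jw_1|\le C_j|x|^{-j}$ for $j\ge1$.

Define the symmetric matrices
$$\tau_r(z)=\mathcal Q\big[\chi_r(x-z)\,\nabla w_r(x-y)\otimes(x-y)\big],\qquad\tau=\sum_{r\le L}\tau_r .$$
By (2.2), $|\tau_r(z)|\le Cr^{-2}Y(z,r)^2$. Hence $\tau(z)=O_3(1)$. For an injective map $\Phi$, put
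$$e_r^\Phi(z)=\mathcal Q\big[\chi_r(x-z)\big(w_r(\Phi x-\Phi y)-w_r(x-y)\big)\big].$$

**Lemma 5.1.** *Let $r\le\lambda$, and let $v$ be a $C^2$ vector field with $\|Dv\|_\infty+\lambda\|D^2v\|_\infty\le\epsilon\le\frac12$. Then*
$$\big|\mathcal Q[\chi_r(x-z)\nabla w_r(x-y)\cdot(v(x)-v(y))]-Dv(z):\tau_r(z)\big|\le C\frac{\epsilon r}\lambda\,\frac{Y(z,r)^2}{r^2},\tag{5.1}$$
$$\big|e_r^{\mathrm{id}+v}(z)-Dv(z):\tau_r(z)\big|\le C\Big(\epsilon^2+\frac{\epsilon r}\lambda\Big)\frac{Y(z,r)^2}{r^2}.\tag{5.2}$$

*Proof.* All kernels are supported in $B(z,3r)^2$. Put $v_1=v-v(z)$ and $v_2=v_1-Dv(z)(\cdot-z)$. On $B(z,3r)$, for $j\le2$,
$$|D^jv_1|\le C\epsilon r^{1-j},\qquad |D^jv_2|\le C\epsilon(r/\lambda)r^{1-j}.$$
The difference in (5.1) has kernel $\chi_r(x-z)\nabla w_r(x-y)\cdot(v_2(x)-v_2(y))$. In (5.2) there is the additional kernel
$$\chi_r(x-z)\int_0^1(1-s)\,D^2w_r(x-y+sV)[V,V]\,ds,\qquad V=v_1(x)-v_1(y).$$

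For $r\ge2$, these kernels have $\|\cdot\|_{2,r}$ norms at most $C\epsilon(r/\lambda)r^{-2}$ and $C\epsilon^2r^{-2}$ respectively. Only two derivatives of $v$ occur, since each variable is differentiated at most twice.

For $r=1$ the same bounds hold in the supremum norm, because $|v_2(x)-v_2(y)|\le C(\epsilon/\lambda)|x-y|$ and $|V|\le\epsilon|x-y|$. Apply (2.2). ∎

### 5.2 Cutting along a random line

Let $H=H_{\theta,s}=\{x:x\cdot e>s\}$, where $e=(\cos\theta,\sin\theta)$. Write $dH=d\theta\,ds$ and $d_H(x)=\operatorname{dist}(x,\partial H)$. For $r\ge2$ define
$$Y_H(z,r)=Y(z,r)+\sup\Big\{\Big|\int_Hu\,dM\Big|:\ \operatorname{supp}u\subset B(z,5r),\ \|u\|_{2,r}\le1\Big\}.$$
For $r=1$ define
$$Y_H(z,1)=Y(z,1)+\int_{B(z,5)}\log_+(1/d_H)\,d|M| .$$

**Lemma 5.2.** *For $r\in\mathcal D$, $\displaystyle\int_{d_H(z)\le8r}Y_H(z,r)^2\,dH=O_3(r^2)$.*

*Proof.* The term $Y(z,r)$ contributes $O_3(r\log^2(2r))$. For $r=1$, the Cauchy–Schwarz inequality and (2.1) bound the whole integral by $CY(z,1)^2$.

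Let $r\ge2$, and translate so that $z=0$. The Fourier transform of $e^{-|x|}$ is a positive multiple of $(1+|\xi|^2)^{-3/2}$. By the duality of $H^{3/2}$ and $H^{-3/2}$, every $u$ in the supremum satisfies
$$|\nu(u)|^2\le C\iint e^{-|x-y|/r}\,d\nu\,d\nu$$
for all finite signed measures $\nu$. Take $\nu=1_H\eta M$, where $\eta$ is a smooth cutoff at scale $r$, equal to $1$ on $B_{5r}$ and supported in $B_{6r}$.

For $x,y\in B_{6r}$,
$$\int_{|s|\le8r}1_H(x)1_H(y)\,dH=\int_0^{2\pi}\big(8r+\min(x\cdot e,y\cdot e)\big)\,d\theta=16\pi r-2|x-y|.$$
So the integral of the squared supremum is at most
$$Cr\,\mathcal Q\big[\eta(x)\eta(y)f(|x-y|/r)\big],\qquad f(t)=(16\pi-2t)e^{-t}.$$

For $0<|x|\le r$ we have $|D^j(f(|x|/r)-f(0))|\le C_j|x|^{1-j}/r$. A dyadic partition of unity in $|x-y|$ therefore writes the kernel as $K_*+\sum_{r'\le r}K_{r'}$, with the following properties:

* $\|K_*\|_{2,r}\le C$;
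* $K_{r'}$ is supported in $|x-y|\le r'$;
* $\|K_{r'}\|_{2,r'}\le Cr'/r$ for $r'\ge2$, and $|K_1|\le C/r$.

By (2.2) and (3.5), the quadratic form has $L^3$ norm at most
$$C\log^2(2r)+C\sum_{r'\le r}\frac r{r'}\log^2(2r')\le Cr .\qquad∎$$

### 5.3 Slip maps

In this subsection the origin is placed at an arbitrary point of $\operatorname{supp}\varphi$. Let $\lambda\in\mathcal D$. Call a deterministic $C^2$ vector field $\xi$ *admissible* if it is supported in $B_\lambda$, $\operatorname{div}(\mu\xi)=0$, and $\|\xi\|_{2,\lambda}\le C\lambda$.

**Lemma 5.3.** *Let $\lambda$ exceed a large constant. Let $(\xi_H)$ be a measurable family of admissible fields, with $\xi_H$ tangent to $\partial H$ along $\partial H$. Then*
$$\frac1\lambda\int_{|s|\le\lambda}\Big|\int_HD\xi_H:\tau\Big|\,dH=O_3\big(\lambda^{3/2}\log^{1/2}\lambda\big).$$
*The same bound holds for $\int_{\mathbb R^2}D\xi:\tau$, for any admissible $\xi$.*

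*Proof.* Let $t=\pm(\lambda^{-1}\log\lambda)^{1/2}$. Fix $H$, and let $\Psi=\mathrm{id}+v$ be the flow of $\xi_H$ at time $t$. Gronwall's inequality gives
$$\|v\|_{2,\lambda}\le C|t|\lambda,\qquad Dv=tD\xi_H+O(t^2).$$
The map $\Psi$ preserves $\mu$, $H$ and $B_\lambda$, and is the identity outside $B_\lambda$. It multiplies distances by factors in $[\frac12,\frac32]$, and hence does the same to $d_H$.

Define the *slip map* $\Phi$ to be $\Psi$ on $H$ and the identity on $H^c$. It is a bijection preserving $\mu$ and $\zeta$.

*Step 1: change of variables.* We have $\mathbb Ee^{\mathcal Z_H}=1$, where
$$\mathcal Z_H=-\beta(F\circ\Phi-F)+\sum_{x_i\in H}\log\det D\Psi(x_i).$$
Hence $(\mathcal Z_H)_+=O_3(1)$.

The function $q=\log\det D\Psi$ is supported in $B_\lambda$ and equals $\log\mu-\log\mu\circ\Psi$ on $\Omega$. Thus $\|q\|_{2,\lambda}\le C$ and $\int_Hq\,d\mu=0$. The Jacobian sum therefore equals $\int_Hq\,dM$, and its absolute value is at most $CY_H(0,\lambda)$.

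*Step 2: long-range interaction.* Since $\Phi$ preserves $\mu$, moving the particles replaces $M$ by $\Phi_\#M$. With $\nu=\Phi_\#M-M$,
$$F\circ\Phi-F=\sum_{r\le\lambda}\int e^\Phi_r(z)\,dz+\nu(h*\chi_\lambda)+\frac12\iint g_\lambda(x-y)\,d\nu\,d\nu .$$
We have $\nu(f)=\int_H(f\circ\Psi-f)\,dM$, so
$$|\nu(f)|\le CY_H(0,\lambda)\max_{j=1,2}\lambda^j\sup_{B_\lambda}|D^jf| .$$
For $j\ge1$ we have $|D^jg_\lambda|\le C_j\lambda^{-j}$, and $|D^j(h*\chi_\lambda)|\le C_j\lambda^{-j}Y(0,\lambda)$ on $B_\lambda$. So the two terms containing $\nu$ are bounded in absolute value by $CY_H(0,\lambda)^2$.

*Step 3: away from the line.* Both $e_r^\Phi(z)$ and $D\xi_H(z)$ vanish for $|z|>3\lambda$. Suppose $d_H(z)>4r$.

If $z\notin H$, then $e^\Phi_r(z)=0$. If $z\in H$, then every $x\in B(z,r)$ lies in $H$ and has $d_H(\Psi x)>r$. So $w_r(\Psi x-y)=w_r(\Psi x-\Psi y)=0$ for $y\notin H$, and therefore $e_r^\Phi(z)=e_r^\Psi(z)$. Using (5.2), we get in both cases
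$$\big|e^\Phi_r(z)-t\,1_H(z)\,D\xi_H(z):\tau_r(z)\big|\le C\big(t^2+|t|r/\lambda\big)\,r^{-2}Y(z,r)^2 .$$

*Step 4: near the line.* Suppose $d_H(z)\le4r$. We claim that
$$|e_r^\Phi(z)|+|\tau_r(z)|\le Cr^{-2}\sum_{j=-1}^1Y_H(\Psi^jz,r)^2.\tag{5.3}$$
The bound on $\tau_r$ is already known. For $e_r^\Phi$, split $M=1_HM+1_{H^c}M$ in both variables. The kernels that occur are
$$\chi_r(x-z)\,w_r(\Psi^ix-\Psi^jy),\qquad i,j\in\{0,1\}.$$
Each is supported in $B(z,r)\times B(\Psi^{i-j}z,5r)$.

For $r\ge2$, their $\|\cdot\|_{2,r}$ norms are at most $Cr^{-2}$. By its definition and (2.1), $Y_H$ controls integrals against both $1_HM$ and $1_{H^c}M$. Applying this in each variable gives (5.3).

For $r=1$, we use
$$|w_1(\Phi x-\Phi y)-w_1(x-y)|\le C+C\log_+(1/d_H(x)).$$
If $x,y$ lie on the same side of the line, this holds because the two distances are comparable. Otherwise it holds because both distances are at least $d_H(x)/2$. Integrating against $|M|\otimes|M|$ gives (5.3).

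*Step 5: conclusion.* The maps $\Psi^{\pm1}$ preserve $B_{3\lambda}$, have Jacobians comparable to $1$, and at most double $d_H$. Steps 1–4 therefore give
$$-\beta t\int_HD\xi_H:\tau\le(\mathcal Z_H)_++C\mathcal E+C\mathcal B_H,$$
where
$$\mathcal E=\sum_{r\le\lambda}\Big(t^2+\frac{|t|r}\lambda\Big)r^{-2}\int_{B_{3\lambda}}Y(z,r)^2dz+\sum_{r>\lambda}r^{-2}\int_{B_\lambda}Y(z,r)^2dz,$$
$$\mathcal B_H=Y_H(0,\lambda)^2+\sum_{r\le\lambda}r^{-2}\int_{B_{3\lambda}}1_{d_H(z)\le8r}\,Y_H(z,r)^2dz .$$
The last sum in $\mathcal E$ accounts for the terms $\tau_r$ with $r>\lambda$.

By (3.4),
$$\mathcal E=O_3(t^2\lambda^2+|t|\lambda+\log^2\lambda)=O_3(\lambda\log\lambda).$$
By Fubini's theorem and Lemma 5.2, each of the $O(\log\lambda)$ terms of $\lambda^{-1}\int_{|s|\le\lambda}\mathcal B_H\,dH$ is $O_3(\lambda)$. Use both signs of $t$, average over $H$, and divide by $|t|$. This proves the first assertion.

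For the second, run the same argument with $H=\mathbb R^2$ and $\Phi=\Psi$. Step 4 is then not needed, and $\mathcal B_H$ is replaced by $Y(0,\lambda)^2$. ∎

Let $\Theta=\mu^{-1}\big(\tau-\frac12(\operatorname{tr}\tau)I\big)$.

**Lemma 5.4.** *If $u\in C^3$ is supported in $B_\lambda$ and $\|u\|_{3,\lambda}\le1$, then $\int u\,\Theta=O_3(\lambda^{3/2}\log^{1/2}(2\lambda))$.*

*Proof.* For bounded $\lambda$ this follows from $\tau=O_3(1)$. Otherwise, for $|s|\le\lambda$ set
$$\xi_{H_{\theta,s}}=\frac\lambda\mu\,\nabla^\perp\big((x\cdot e-s)u\big),\qquad \Xi_\theta=\frac1\mu\,\nabla^\perp\Big(\frac12(x\cdot e+\lambda)^2u\Big).$$
These fields are admissible. On $\partial H$ we have $\xi_H=\lambda\mu^{-1}u\,e^\perp$, which is tangent to $\partial H$.

Direct integration gives $\Xi_\theta(x)=\lambda^{-1}\int_{-\lambda}^{x\cdot e}\xi_{H_{\theta,s}}(x)\,ds$ on $B_\lambda$. Differentiating,
$$D\Xi_\theta=\frac1\lambda\int_{-\lambda}^\lambda1_H\,D\xi_H\,ds+\frac u\mu\,e^\perp\otimes e .$$
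Contract with $\tau$ and integrate over the plane:
$$e^\perp\cdot\Big(\int u\,\Theta\Big)e=\int D\Xi_\theta:\tau-\frac1\lambda\int_{-\lambda}^\lambda\Big(\int_HD\xi_H:\tau\Big)ds .$$
Every traceless symmetric matrix $T$ satisfies $\int_0^{2\pi}|e^\perp\cdot Te|\,d\theta=c|T|$. Take absolute values, integrate in $\theta$, and apply Lemma 5.3. ∎

### 5.4 The stress law

Let $\bar Y$ be the sum of $Y(z,L)$ over an $L$-net of $\operatorname{supp}\varphi$ of bounded cardinality. Then $\bar Y^2=O_3(\log^2L)$. For $u$ supported within distance $L$ of $\operatorname{supp}\varphi$, (2.1) and a partition of unity give
$$|M(u)|\le CL^{2-k}\|u\|_{k,L}\,\bar Y\quad(k=0,1,2),\qquad \#\operatorname{supp}\varphi\le CL^2\bar Y.\tag{5.4}$$

**Proposition 5.5.** *Let $G$ be a deterministic $C^1$ matrix field supported in $\operatorname{supp}\varphi$, with $\|G\|_{1,L}\le1$. Then*
$$\int G:\tau=\frac14\int\operatorname{tr}G\,d\mu+O_3\big(L^{3/2}\log^{1/2}L\big).$$

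*Proof.* Write $G:\tau=\mu G:\Theta+\frac12\operatorname{tr}G\,\operatorname{tr}\tau$. For a function $q$, write $q_r=q*\chi_r$.

*Traceless part.* Let $q$ be an entry of $\mu G$. Since $-\Delta w_r=2\pi(\chi_{r/2}-\chi_r)$ for $r\ge2$,
$$q=\int q(z)\chi_L(\cdot-z)\,dz-\frac1{2\pi}\sum_{2\le r\le L}\int\nabla q(z)\cdot\nabla w_r(\cdot-z)\,dz+(q-q_1).$$
Integrate this against $\Theta$. By Lemma 5.4, the first term gives $O_3(L^{3/2}\log^{1/2}L)$. The term of scale $r$ gives $O_3(Lr^{1/2}\log^{1/2}(2r))$, because $\|\nabla q\|_{L^1}\le CL$ and $\|\nabla w_r\|_{3,r}\le C/r$. The last term gives $O_3(L)$, because $\|q-q_1\|_{L^1}\le CL$. The total is $O_3(L^{3/2}\log^{1/2}L)$.

*Trace part.* Now let $q=\operatorname{tr}G$. The function $\phi_r(x)=1+x\cdot\nabla g_r(x)=\phi_1(x/r)$ is smooth, supported in $B_r$, and equal to $1$ at $0$. For $x\ne0$,
$$x\cdot\nabla w_1=-\phi_1,\qquad x\cdot\nabla w_r=\phi_{r/2}-\phi_r\quad(r\ge2).$$
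Summation by parts gives $\int q\operatorname{tr}\tau=\frac12\iint_{x\ne y}K\,dM\,dM$, where
$$K(x,y)=\sum_{r<L}(q_{2r}-q_r)(x)\,\phi_r(x-y)-q_L(x)\,\phi_L(x-y).$$
Since $K(x,x)=-q_1(x)$, restoring the diagonal gives
$$\int q\operatorname{tr}\tau=\mathcal Q[K]+\frac12\sum_iq_1(x_i).$$
We have $\|q_{2r}-q_r\|_{2,r}\le Cr/L$ and $\|q_L\|_{2,L}\le C$. So (3.5) gives
$$\mathcal Q[K]=O_3\Big(\sum_r\frac Lr\log^2(2r)\Big)=O_3(L).$$
By (5.4) with $k=1$, $\sum_iq_1(x_i)=\int q\,d\mu+O_3(L\log L)$. ∎

## 6. The Ward identity

Define
$$\psi=\frac{\nabla\varphi}{2\pi\beta\mu},\qquad \mathcal L=\sum_i\psi(x_i)\cdot\nabla_{x_i},\qquad K(x,y)=\nabla g(x-y)\cdot(\psi(x)-\psi(y)).$$
Then $\|\psi\|_{2,L}\le C/L$. Differentiating $F$ and symmetrizing,
$$\mathcal LF=\iint_{x\ne y}\psi(x)\cdot\nabla g(x-y)\,d(M+\mu)(x)\,dM(y)=\mathcal Q[K]+\int\mu\psi\cdot\nabla h=\mathcal Q[K]+\frac X\beta .$$
Put
$$a=\sum_i\operatorname{div}\psi(x_i)-\beta\mathcal Q[K],\qquad S=X-a,\qquad \Gamma=\mathcal LX=\sum_i\frac{|\nabla\varphi|^2}{2\pi\beta\mu}(x_i).$$

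Change variables by the flow of $\psi$, which preserves $\zeta$, and differentiate at time $0$. This gives
$$\mathbb E[\mathcal LG]=\mathbb E[SG]\tag{6.1}$$
for every $G$ that is $C^1$ on configurations of distinct points, with $G$ and $\mathcal LG$ bounded. Dominated convergence applies because $K$ is bounded, so that $\mathcal LF$ is bounded for fixed $N$. The formulas below show that $X,a,\Gamma$ and their $\mathcal L$-derivatives are also bounded for fixed $N$.

**Proposition 6.1.** *Let $\varepsilon_n=n^{-1}\log^3n$. There is a constant $c_0>0$ such that:*

1. *$a=b+O_3(\delta_n)$;*
2. *$\Gamma-\sigma^2$, $\mathcal L\Gamma$ and $\mathcal La$ are all $O_3(\varepsilon_n)$;*
3. *$\mathbb P(\Gamma\le2c_0)\le e^{-cn^2}$.*

*Proof.* Write $K=K^0+K^1$, where $K^0$ and $K^1$ are defined like $K$, with $g$ replaced by $w=g-g_L$ and by $g_L$ respectively. Let $\tilde h=h*\chi_L$. Then $\mathcal Q[K^1]=M(\psi\cdot\nabla\tilde h)$. On $\operatorname{supp}\varphi$ we have $|D^j\tilde h|\le CL^{-j}\bar Y$ for $1\le j\le3$.

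**(1)** By (5.4), $|\mathcal Q[K^1]|\le CL^{-2}\bar Y^2$. Apply (5.1) with $v=\psi$, $\lambda=L$ and $\epsilon=CL^{-2}$, integrate in $z$, and sum over $r$. This gives $\mathcal Q[K^0]=\int D\psi:\tau+O_3(1/L)$. By Proposition 5.5,
$$\mathcal Q[K]=\frac14\int\operatorname{div}\psi\,d\mu+O_3(\delta_n).$$
By (5.4) with $k=1$, $M(\operatorname{div}\psi)=O_3(L^{-1}\log L)$. Two integrations by parts give $\int\operatorname{div}\psi\,d\mu=\frac1{2\pi\beta}\int\Delta\varphi\log\mu$. Hence $(1-\frac\beta4)\int\operatorname{div}\psi\,d\mu=b$, which proves (1).

**(2)** By (5.4), $|\Gamma-\sigma^2|=|M(\psi\cdot\nabla\varphi)|\le CL^{-2}\bar Y$. Both $\mathcal L\Gamma$ and $\mathcal L\sum_i\operatorname{div}\psi(x_i)$ are sums of at most $CL^2\bar Y$ terms of size $O(L^{-4})$. It remains to bound $\mathcal L\mathcal Q[K]$.

For the long-range part,
$$\mathcal L\mathcal Q[K^1]=\sum_i\big(\psi\cdot\nabla(\psi\cdot\nabla\tilde h)\big)(x_i)+M(\psi\cdot\nabla\mathcal L\tilde h).$$
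Here $\mathcal L\tilde h=-\sum_j\psi(x_j)\cdot\nabla g_L(\cdot-x_j)$ satisfies $\|\mathcal L\tilde h\|_{3,L}\le C\bar Y$. By (5.4), both terms are at most $CL^{-2}\bar Y^2$ in absolute value.

The kernel $K^0$ is symmetric, and its gradient is $O(L^{-2}|x-y|^{-1})$, which is locally integrable. Differentiating as we did for $F$, and integrating by parts in the term containing $\mu$,
$$\mathcal L\mathcal Q[K^0]=\sum_{r\le L}\mathcal Q[K_r']-\frac{M(u)}{2\pi\beta},\qquad u(y)=\int\Delta\varphi(x)K^0(x,y)\,dx .$$
Here, with $\tilde\psi=(D\psi)\psi$,
$$K'_r=D^2w_r(x-y):(\psi(x)-\psi(y))^{\otimes2}+\nabla w_r(x-y)\cdot(\tilde\psi(x)-\tilde\psi(y)).$$
Since $|D\psi|^2+|D\tilde\psi|\le CL^{-4}$, we have $\|K'_r\|_{1,r}\le CL^{-4}$ for $r\ge2$, and $|K_1'|\le CL^{-4}$. Apply (3.5) with $k=1$ and $k=0$ respectively. Summing over $r$ gives $O_3(L^{-2}\log^3L)$.

Finally, $u$ is supported within distance $L$ of $\operatorname{supp}\varphi$, and $|u|\le CL^{-2}$. Its gradient is
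$$\nabla u(y)=-\int_{B_L}\Delta\varphi(y+z)\Big[D^2w(z)\big(\psi(y+z)-\psi(y)\big)+D\psi(y)^T\nabla w(z)\Big]dz .$$
The bracket is $O(L^{-2}/|z|)$, and its $y$-gradient is $O(L^{-3}/|z|)$. Hence $\|u\|_{2,L}\le CL^{-2}$, and $|M(u)|\le CL^{-2}\bar Y$. This proves (2).

**(3)** By (H2), $|\nabla\varphi|\ge c/R$ on some disc $B(z,r)$ with $cR\le r\le L$. Thus $\Gamma\ge cR^{-2}\,\#B(z,r)$. Apply Proposition 4.1. ∎

## 7. Proof of Theorem 1

**Mean and variance.** Take $G=1$, $G=S$ and $G=a$ in (6.1):
$$\mathbb ES=0,\qquad \mathbb ES^2=\mathbb E\Gamma-\mathbb E\mathcal La,\qquad \mathbb E[Sa]=\mathbb E\mathcal La .$$
In particular $\mathbb ES^2\le C$. Since $X=S+a$,
$$\mathbb EX=\mathbb Ea,\qquad \operatorname{Var}X=\sigma^2+\operatorname{Var}a+O(\varepsilon_n).\tag{7.1}$$
With Proposition 6.1(1), this gives the stated bounds on the mean and the variance.

**A Stein equation with a variable centre.** By (H2), $c\le\sigma\le C$. Let $\gamma=\gamma_{0,\sigma^2}$, with distribution function $\mathcal N$. For $u\in C_c^\infty(\mathbb R)$ define
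$$f(x,m)=\sigma^{-2}\int u(y)\,J(x-m,y-m)\,dy,\qquad J(w,z)=\frac{\gamma(z)}{\gamma(w)}\big(1_{z<w}-\mathcal N(w)\big).$$
Differentiation gives
$$\sigma^2\partial_xf-(x-m)f=u(x)-\int u\,\gamma_{m,\sigma^2}.\tag{7.2}$$
With $w=x-m$ and $z=y-m$, the indicator does not depend on $m$. So the $m$-derivative of $J(x-m,y-m)$ is $\sigma^{-2}(z-w)J+\gamma(z)$.

To bound $J$, we may assume by symmetry that $z<w$. If $w\le0$, then $|J|\le e^{-(z-w)^2/(2\sigma^2)}$. If $w>0$, the Mills ratio bound gives $|J|\le C\gamma(z)/(1+w)$. In both cases
$$(1+|z-w|)\,|J|\le C\big(e^{-c(z-w)^2}+e^{-cz^2}\big).$$
Therefore
$$\|f\|_\infty+\|\partial_mf\|_\infty\le C\min(\|u\|_{L^1},\|u\|_{L^\infty}).\tag{7.3}$$

**The density.** Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,c_0]$ and to $1$ on $[2c_0,\infty)$. Put $\vartheta(t)=\sigma^2\eta(t)/t$. Then $\vartheta$ and $\vartheta'$ are bounded, and $|\vartheta(t)-\eta(t)|\le C|t-\sigma^2|$.

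Apply (6.1) to $G=\vartheta(\Gamma)f(X,a)$. Using $\mathcal LX=\Gamma$, $S=X-a$ and (7.2), we obtain
$$\mathbb E\Big[\eta(\Gamma)\Big(u(X)-\int u\,\gamma_{a,\sigma^2}\Big)\Big]=\mathbb E\Big[(\vartheta-\eta)(\Gamma)\,Sf-\vartheta(\Gamma)\,\partial_mf\,\mathcal La-\vartheta'(\Gamma)\,f\,\mathcal L\Gamma\Big].$$
By (7.3), Proposition 6.1(2) and $\mathbb ES^2\le C$, the right side is at most $C\varepsilon_n\min(\|u\|_{L^1},\|u\|_{L^\infty})$ in absolute value. By Proposition 6.1(3), $\mathbb E[1-\eta(\Gamma)]\le e^{-cn^2}$.

By duality, the positive measure $u\mapsto\mathbb E[\eta(\Gamma)u(X)]$ has a density $p$, and
$$\|p-\mathbb E\gamma_{a,\sigma^2}\|_*\le C\varepsilon_n.\tag{7.4}$$
The rest of the law of $X$ is the positive measure $u\mapsto\mathbb E[(1-\eta(\Gamma))u(X)]$, of mass at most $e^{-cn^2}$.

**The rates.** Let $m=\mathbb EX=\mathbb Ea$. By Proposition 6.1(1), $\mathbb E|a-m|^3\le C\delta_n^3$. Taylor's formula in the norm $\|\cdot\|_*$, followed by the heat equation $\partial_v\gamma_{m,v}=\frac12\gamma_{m,v}''$, gives
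$$\mathbb E\gamma_{a,\sigma^2}=\gamma_{m,\sigma^2}+\tfrac12\operatorname{Var}(a)\,\gamma''_{m,\sigma^2}+O(\delta_n^3)=\gamma_{m,\,\sigma^2+\operatorname{Var}a}+O(\delta_n^3).$$
Since $\varepsilon_n\le C\delta_n^3$, (7.1) and (7.4) yield $\|p-\gamma_{\mathbb EX,\operatorname{Var}X}\|_*\le C\delta_n^3$. Replacing $\operatorname{Var}X$ by $\sigma^2$ costs $C\delta_n^2$. Replacing $\mathbb EX$ by $b$ costs $C\delta_n$. ∎
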